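\documentclass[10pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathcal S}
\newcommand{\bx}{\boxtimes}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{The Projective Dimension of the Oscillator Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(G,G')$ be an irreducible reductive dual pair over a $p$-adic field $F$, with oscillator representation $\omega$. To an irreducible representation $\pi$ of $G$, Adams, Prasad and Savin \cite{APS} attach the smooth $G'$-modules $\Ext^i_G(\omega,\pi)^\infty$. The module with $i=0$ is the contragredient of the big theta lift $\Theta(\pi)$. Their main theorem evaluates the alternating sum: for the pair $(\GL(m),\GL(n))$,
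\begin{equation}\label{e:EP}
\sum_i(-1)^i\Ext^i_{\GL(m)}(\omega,\pi)^\infty=
\begin{cases}\pi\times 1_{n-m}&n\ge m\\ 0&n<m.\end{cases}
\end{equation}
To pass from this formula to $\Theta(\pi)$ one has to know which terms are present. They show that the sum stops at the rank of $G$. When $G$ is the smaller member they ask whether it stops at $i=0$, and even whether $\omega$ is projective \cite[Question 6.3]{APS}.

For type II pairs with $n\ge m$ a good deal has been learned since. Building on \cite{FSX}, Chen, Li, Long, Tang and Zou \cite{CLLTZ} proved that the higher terms vanish if $L(s,\pi)$ or $L(s,\pi^\vee)$ is regular at $s=\frac{1+n-m}2$, and that $\omega$ is projective if and only if $n\ge 2m-1$. They also gave an upper bound for the projective dimension, and raised the problem of understanding it. Droschl \cite{Dro} computed all the terms when $\pi$ is a ladder representation, and his answer shows that arbitrarily high degrees occur. For type I pairs, see \cite{LP,CZ} for the stable range and for generic irreducibility of $\Theta(\pi)$, and \cite{Lang} for projectivity over the real numbers.

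Here we decide, for every dual pair, every degree and every cuspidal support, whether the term of that degree can be non-zero. We begin with type II pairs, where $\GL(m)$ may be taken over any division algebra. Write $x$ for the unramified character $\nu^x$ of $\GL(1)$, where $\nu$ is the modulus, and $[x,y]$ for $\{x,x+1,\dots,y\}$. For $h\ge\max(0,m-n)$ let $R_h$ be the multiset
$$
R_h=\sum_{i=1}^h\Big[\tfrac{1+m-n}2-i,\ \tfrac{1+n-m}2+h-i\Big].
$$
It is the cuspidal support of a Speh representation whose diagram is an $h\times(h+1+n-m)$ rectangle. For $0\le h<m-n$ put $R_h=R_{m-n}$.

\begin{theorem}\label{t:II}
Consider the dual pair $(\GL(m),\GL(n))$, with $m,n$ arbitrary.
\begin{enumerate}
\item[(1)] Let $h\ge0$ and let $\fc$ be a cuspidal support for $\GL(m)$. There is an irreducible $\pi$ with cuspidal support $\fc$ and $\Ext^h_{\GL(m)}(\omega,\pi)\ne0$ if and only if $\fc$ contains $R_h$.
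\item[(2)] The projective dimension of $\omega$ as a $\GL(m)$-module is
$$\max\{h\ge0\mid h(h+1+n-m)\le m\}.$$
\end{enumerate}
\end{theorem}

Part (2) is the exact point at which the sum \eqref{e:EP} stops. For $n=m$ it is about $\sqrt m$.

For unitary representations we can treat each $\pi$ separately. A unitary irreducible representation of $\GL(m,F)$ is a product of twisted Speh representations \cite{Tad1}. Call a factor \emph{critical} if its $L$-function has a pole at $s=\frac{1+n-m}2$. A critical factor is built from the Steinberg representation of some $\GL(u)$, and we call $u$ its \emph{height}. The critical factors of height $1$ are characters.

\begin{theorem}\label{t:unitary}
Let $\pi$ be an irreducible unitary representation of $\GL(m,F)$.
\begin{enumerate}
\item[(1)] If $\pi$ has a critical factor, the largest $i$ with $\Ext^i_{\GL(m)}(\omega,\pi)\neq0$ is the largest height of such a factor. Otherwise these groups vanish for $i>0$, and also for $i=0$ if $n<m$.
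\item[(2)] Suppose $n\ge m$. If no critical factor has height $1$, then $\Theta(\pi)$ is the irreducible representation $\pi^\vee\times1_{n-m}$. Otherwise $\Theta(\pi)$ is reducible.
\end{enumerate}
\end{theorem}

Part (1) answers, for unitary representations, the question in \cite[\S1.6]{CLLTZ} of whether vanishing of $\Ext$ forces regularity of an $L$-function. Section \ref{s:example} shows that the answer is negative without unitarity, even for $n=m$. Part (2) proves, over $F$, a conjecture of Wu \cite[Conjecture 1.7]{Wu}. Wu proved the case of a power of a single Speh representation of height greater than $1$, the case of a single factor, and the reducibility when $n=m$.

Theorem \ref{t:II} has an exact analogue for all type I pairs, including the metaplectic and quaternionic ones; see Section \ref{s:typeI}. It implies that $\omega$ is projective over the isometry group of $W$ if and only if $W$ is anisotropic or the other space has Witt index at least $\dim W-1$. This goes one step beyond the stable range, and settles the question of \cite{APS} for these pairs. For $(\Sp(2m),\Or(N))$ with $N$ even we give a formula for the projective dimension.

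Both types are handled by one argument. As in \cite{APS,CLLTZ}, the tool is Kudla's filtration, and as in \cite{CLLTZ} it is combined with the Zelevinsky classification. The new point in the vanishing theorem is that each increase in degree uses up a segment, and that these segments form a ladder. The non-vanishing is proved on rectangles; for type II pairs with $n\ge m$ that step can also be read off from \cite{Dro}. We do not determine the modules $\Ext^i_G(\omega,\pi)^\infty$ for an arbitrary individual $\pi$.

\section{Some background}

All representations are smooth. Let $D$ be a division algebra of finite dimension over $F$, and put $\GL_t=\GL(t,D)$. Let $\nu(g)$ be the factor by which $g\in\GL_t$ scales Haar measure on $D^t$. We write $\times$ for normalized induction, and $r_j$ for the normalized Jacquet functor from $\GL_t$ to $\GL_j\times\GL_{t-j}$. Let $Z[x,y]$ be the character contained in $\nu^x\times\dots\times\nu^y$. Then $Z[x,y]^\vee=Z[-y,-x]$.

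Fix a coset $x_0+\Z$. An irreducible representation of $\GL_t$ is a product $\rho\times\tau$, where $\supp\tau$ lies in $x_0+\Z$ and $\supp\rho$ avoids it. By \cite{Zel}, $\tau$ is attached to a multiset of segments $\Delta_1,\dots,\Delta_l$, and embeds in $Z(\Delta_1)\times\dots\times Z(\Delta_l)$ whenever their right ends are non-increasing. Put $\ell(\tau)=l$. The facts about such $\tau$ quoted in this section are statements about affine Hecke algebras of type A, so they hold for every $D$.

Let $\Tor^G_i(X,Y)$ be the derived functors of the coinvariants $(X\otimes Y)_G$. Their linear duals are $\Ext^i_G(X,Y^\vee)$. They vanish above the split rank of $G$ and satisfy the K\"unneth formula. For a parabolic subgroup $P=MN$, Frobenius reciprocity reads
\begin{equation}\label{e:frob}
\Tor^G_i(X,i_P^GY)\simeq\Tor^M_i(r^G_PX,Y).
\end{equation}
The next lemma is Casselman's computation of the cohomology of generalized Steinberg representations \cite[X.4]{BW}, combined with that of the center.

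\begin{lemma}\label{l:cass}
Let $\tau$ be irreducible. Then $\Tor_p(Z[x,y]^\vee,\tau)=0$ for all $p$, unless $\supp\tau=[x,y]$. In that case it is one dimensional for $p=\ell(\tau)-1$ and $p=\ell(\tau)$, and zero otherwise.
\end{lemma}

We say that a graded representation $X_*$ is \emph{assembled from} a finite list of graded representations if it is obtained from them, using each once, by a sequence of long exact sequences. Exact functors preserve this relation. If $X_i\ne0$, some member of the list is non-zero in degree $i$. If only one member is non-zero, it is isomorphic to $X_*$. We write $X_*\langle l\rangle$ for the graded representation which is $X_{i-l+1}\oplus X_{i-l}$ in degree $i$.

The \emph{rectangle} with $h$ rows, $v$ columns and first content $c$ is the irreducible representation $\tau$ attached to the segments $[c+1-i,c+v-i]$, $1\le i\le h$. We picture it as a diagram whose box $(i,j)$ has content $c+j-i$. Its last box has content $c+v-h$, and its largest content is $c+v-1$. For partitions $\lambda\subset\mu\subset(v^h)$, let $\tau(\mu/\lambda)$ be attached to the rows of $\mu/\lambda$, read as segments. By \cite{KL}, the composition factors of the Jacquet modules of $\tau$ with three blocks are
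\begin{equation}\label{e:KL}
\tau(\lambda)\bx\tau(\mu/\lambda)\bx\tau((v^h)/\mu),
\end{equation}
each occurring once.

Consider the Grothendieck ring of representations supported on unramified characters. Let $\ch$ be the homomorphism from this ring to symmetric functions which sends $Z[x,y]$ to the Schur function $s_{(y-x+1)}$. A partition $\xi$ of $t$ labels an irreducible representation of the maximal compact subgroup $K$ of $\GL_t$, occurring in the functions on flags over the residue field. The coefficient of $s_\xi$ in $\ch(\rho)$ is $\dim\Hom_K(\xi,\rho)$, as one checks on products of characters. The determinantal formula \cite{LM1} and the Jacobi--Trudi identity give
\begin{equation}\label{e:ch}
\ch\tau(\mu/\lambda)=s_{\mu/\lambda}.
\end{equation}

Finally, we use Bernstein's finiteness theorems \cite{Ber}, which apply also to metaplectic and full orthogonal groups. The following is a variant of \cite[Theorem A.1]{CS}.

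\begin{lemma}\label{l:pd}
The projective dimension $h$ of a non-zero finitely generated module $X$ in a Bernstein component is the largest $i$ such that $\Ext^i(X,\pi)\ne0$ for some irreducible $\pi$.
\end{lemma}

\begin{proof}
The component is Noetherian and $h$ is finite, so $\Ext^h(X,Y)\neq0$ for some finitely generated $Y$. This group is finitely generated over the Bernstein center, and $\Ext^h(X,-)$ is right exact. By Nakayama's lemma $\Ext^h(X,Y/\mathfrak mY)\ne0$ for some maximal ideal $\mathfrak m$ of the center. The module $Y/\mathfrak mY$ has finite length.
\end{proof}

\section{Derived theta lifts}

We set up notation that covers both types of dual pair.

In type I, $G$ and $G'$ are the isometry groups of spaces $W$ and $V$ over $D$, replaced by a metaplectic cover when necessary. Put
$$a=a(W,V)=\tfrac12(\dim W-\dim V)+\kappa.$$
Here $\kappa=1,0,\frac12,\frac34,\frac14$ according as $W$ is symplectic, orthogonal, unitary, quaternionic Hermitian or quaternionic skew-Hermitian. Thus $a(V,W)=1-a(W,V)$. Let $G^{(t)}$ be the group obtained by removing $t$ hyperbolic planes. We write $\tau\rtimes\pi$ for induction from $\GL_t\times G^{(t)}$, and $r_t$ for the corresponding Jacquet functor.

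The oscillator representation involves characters $\chi_V,\chi_W$ of the groups $\GL_t$ (see \cite{GT,GS}), which we absorb in the notation. On a Levi subgroup of $G$, the symbol $\tau$ stands for $\tau\chi_V$ in representations coming from $\omega$, and for $\tau\chi_V^{-1}$ in representations paired with $\omega$. The same applies to $G'$ and $\chi_W$.

In type II, $(G,G')=(\GL_m,\GL_n)$, $G^{(t)}=\GL_{m-t}$, and $\rtimes$ means $\times$. Fix a real number $a_0$, put $a=a_0+m-n$, and let $\omega$ act on $\Sch(M_{n\times m}(D))$ by
\begin{equation}\label{e:omega}
\omega(g,g')f(x)=\nu(g)^{n+\frac{1-m}2-a_0}\,\nu(g')^{a_0-\frac{1+n}2}f(g'^{-1}xg).
\end{equation}
The Fourier transform exchanges $G$ and $G'$, and replaces $(a,a_0)$ by $(1-a,1-a_0)$. The unitary normalization of \cite{APS} is the case $a_0=\frac{1+n-m}2$. We keep $a_0$ fixed when $m$ and $n$ vary.

\begin{theorem}[Kudla's filtration]\label{t:kudla}
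The Jacquet module $r_t\omega$, taken with respect to $G$, has a filtration whose quotients are indexed by $i+j=t$. They are parabolically induced to $\GL_t\times G^{(t)}\times G'$ from the representations
$$Z[1-a,j-a]\bx\Sch(\GL_i)\bx\omega'$$
of $(\GL_j\times\GL_i)\times G^{(t)}\times(\GL_i\times G'^{(i)})$. The two copies of $\GL_i$ act by translation on $\Sch(\GL_i)$, and $\omega'$ is the oscillator representation of $(G^{(t)},G'^{(i)})$. The term is absent if $G'^{(i)}$ does not exist. The same holds with $G$ and $G'$ exchanged and $a$ replaced by $1-a$.
\end{theorem}

For type I see \cite{Kud}, \cite[3.IV.5]{MVW}, \cite[Lemma 5.1]{GT} and \cite[\S4]{GS}. For type II see \cite[\S3]{Min}. In that case one filters by the rank $i$ of the first $t$ columns of $x$, and integrates over the upper right $i\times(m-t)$ block; the characters are read off from \eqref{e:omega}.

Let $G$ and $G'$ vary in their towers. A representation $\pi$ of $G$ and the number $a$ determine $G'$, and we put
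$$\Theta^a_i(\pi)=\Tor_i^G(\omega,\pi).$$
This is a smooth $G'$-module, understood to be $0$ if there is no such $G'$. For $\pi$ irreducible,
\begin{equation}\label{e:dual}
\Ext^i_G(\omega,\pi)^\infty\simeq\Theta^a_i(\pi^\vee)^\vee,\qquad \Theta(\pi)=\Theta^a_0(\pi^\vee).
\end{equation}

\begin{lemma}\label{l:ind}
Let $\tau$ and $\pi$ have finite length. Then $\Theta^a_*(\tau\rtimes\pi)$ is assembled from $\tau\rtimes\Theta_*^a(\pi)$ and the representations
$$\big(\tau_2\rtimes\Theta_*^{a-j}(\pi)\big)\langle\ell(\tau_1)\rangle.$$
Here $j\ge1$, and $\tau_1\bx\tau_2$ runs over the composition factors of $r_j\tau$ with $\supp\tau_1=[a-j,a-1]$.
\end{lemma}

\begin{proof}
By \eqref{e:frob} we must pair $r_t\omega$ with $\tau\bx\pi$. Take the quotient of Kudla's filtration indexed by $(i,j)$. Induction in the $G'$ variable commutes with $\Tor$. Applying \eqref{e:frob} inside $\GL_t$ replaces $\tau$ by $r_j\tau$. Pairing with $\Sch(\GL_i)$ is exact, and transfers $\tau_2$ to the other copy of $\GL_i$. The pair $(G^{(t)},G'^{(i)})$ has parameter $a-j$. Now use the K\"unneth formula and Lemma \ref{l:cass}.
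\end{proof}

Call $\tau$ \emph{$a$-regular} if there are no such factors $\tau_1\bx\tau_2$. Then
\begin{equation}\label{e:pull}
\Theta^a_i(\tau\rtimes\pi)\simeq\tau\rtimes\Theta^a_i(\pi),
\end{equation}
naturally in $\tau$ and $\pi$. This applies if $\supp\tau$ avoids $a+\Z$, and if $\tau$ is a rectangle with first content at least $a$. In type II the isomorphism comes from the stratum where the first $t$ columns are independent. By Fubini's theorem it is therefore compatible with induction in stages.

\begin{lemma}\label{l:jac}
The Jacquet module $r_t\Theta^a_*(\pi)$ is assembled from the representations
$$Z[a,a+j-1]\times\Theta_*^{a+j}(r_{t-j}\pi)\qquad(0\le j\le t).$$
Here $\Theta^{a+j}_*$ is applied in the $G^{(t-j)}$ variable, and the action of $\GL_{t-j}$ is retained. The term is absent if $G^{(t-j)}$ does not exist.
\end{lemma}

\begin{proof}
The Jacquet functor for $G'$ is exact and commutes with $\Tor^G$. Apply Theorem \ref{t:kudla} on the side of $G'$, and then \eqref{e:frob} for $G$.
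\end{proof}

Call a representation of $G$ \emph{basic} if it is killed by $r_t$ for all $t\ge1$. In type I this means cuspidal, with the understanding that $\Or(1,1)$ has no such representations. In type II it means that $G=\GL_0$. Basic representations are projective, and every representation is the direct sum of its basic part and a part with no basic subquotient.

Fix an irreducible basic representation $\sigma$ of a group $G_0$ in the first tower. There is a number $a_0$ with the following properties:
\begin{equation}\label{e:first}
\begin{aligned}
&\Theta_0^a(\sigma)=0\text{ for }a>a_0;\\
&\Theta^a_0(\sigma)\text{ is irreducible for }a\le a_0,\text{ and basic only for }a=a_0.
\end{aligned}
\end{equation}
In type I this is the theorem on first occurrence \cite{Kud}, \cite[3.IV.4]{MVW}. In type II it holds with the constant $a_0$ of \eqref{e:omega}. Write $\Theta^{a_0}_0(\sigma)=\sigma'^\vee$, a basic representation of a group $G_0'$. The relation between $\sigma$ and $\sigma'$ is symmetric, with $a_0$ replaced by $1-a_0$. Let $G_r$ and $G'_{r'}$ be the groups $r$ and $r'$ steps above $G_0$ and $G'_0$. For this pair $a-a_0=r-r'$.

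Lemma \ref{l:jac} gives $r_{a_0-a}\Theta_0^a(\sigma)=Z[a,a_0-1]\bx\sigma'^\vee$ for $a\le a_0$. Hence, by Lemma \ref{l:ind}, $\Theta^a_*(\tau\rtimes\sigma)$ has finite length when $\tau$ does. If $\tau$ is supported on unramified characters, its constituents are supported on unramified characters and $\sigma'^\vee$.

We also need the geometric lemma \cite{Tad2,HM}. It says that $r_t(\tau\rtimes\sigma)$ has a filtration with quotients
\begin{equation}\label{e:geom}
(\tau_1\times\tau_3^*)\bx(\tau_2\rtimes\sigma).
\end{equation}
Here $\tau_1\bx\tau_2\bx\tau_3$ runs over the composition factors of the Jacquet modules of $\tau$ for which the sizes of $\tau_1$ and $\tau_3$ add up to $t$. The star is the conjugate dual. It sends $Z[x,y]$ to $Z[-y,-x]$, so it preserves $\ch$. In type II only the terms with $\tau_3$ empty occur.

\begin{lemma}\label{l:fg}
For $K'\subset G'$ open compact, every Bernstein component of $\omega^{K'}$ is a finitely generated $G$-module.
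\end{lemma}

\begin{proof}
Suppose the component has basic part $\sigma$, a representation of $G^{(t)}$. The functor taking $X$ to the $\sigma$-isotypic part of $r_tX$ is exact, and kills no non-zero module in the component. So it suffices to show that this functor takes $\omega^{K'}$ to a Noetherian module. In Theorem \ref{t:kudla}, the $\sigma$-isotypic part of $\omega'$ is admissible by \eqref{e:first}. Taking $K'$-invariants in the corresponding quotient gives a finite sum of direct summands of $\GL_t$-modules $Z[1-a,j-a]\times\ind_K^{\GL_i}1$, with $K$ open compact. These are finitely generated, hence Noetherian.
\end{proof}

\begin{lemma}\label{l:semi}
Let $\rho$ and $\pi$ have finite length. For all open compact $K'\subset G'$,
$$\dim\Theta^a_i(\rho\rtimes\pi)^{K'}\ge\dim\big(\rho\rtimes\Theta^a_i(\pi)\big)^{K'}.$$
\end{lemma}

\begin{proof}
The representations $\pi_x=\rho\nu^x\rtimes\pi$, $x\in\mathbb C$, pair with only finitely many components of $\omega^{K'}$. By Lemma \ref{l:fg} these have a resolution by finite sums of modules $\ind_K^G1$. Pairing it with $\pi_x$ gives a complex of finite dimensional spaces independent of $x$, whose differentials depend algebraically on the character $\nu^x$. So $\dim\Theta^a_i(\pi_x)^{K'}$ is at least its generic value. For $x$ outside a countable set \eqref{e:pull} applies, and $\dim(\rho\nu^x\rtimes\Theta^a_i(\pi))^{K'}$ does not depend on $x$.
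\end{proof}

\section{Vanishing}

Keep $\sigma$ and $a_0$ fixed. Define multisets $R_h$ by
\begin{equation}\label{e:R}
R_h=\sum_{i=1}^h[a-i,\,a_0+h-i]\qquad\text{for }h\ge h_0:=\max(0,a-a_0),
\end{equation}
and $R_h=R_{h_0}$ for $0\le h<h_0$. Thus $R_{h_0}=[a_0,a-1]$, which is empty if $a\le a_0$. The $R_h$ increase with $h$, and $R_h$ has $h(h+1+a_0-a)$ elements for $h\ge h_0$.

A cuspidal support $\fc=(\rho_1,\dots,\rho_l;\sigma)$ \emph{contains} $R_h$ if the characters $\nu^x$, $x\in R_h$, occur among the $\rho_i$, counting multiplicities. In type I we may first replace some $\rho_i$ by $\rho_i^*$, which does not change $\fc$.

\begin{lemma}\label{l:base}
Suppose $\tau$ is irreducible and $\Theta^a_i(\tau\rtimes\sigma)\neq0$. Then $\supp\tau$ contains $[a_0,a-1]$. If $i>0$ it contains $a_0$.
\end{lemma}

\begin{proof}
Choose $t$ maximal with $r_t\Theta^a_i(\tau\rtimes\sigma)\ne0$. This is a basic representation of $G'^{(t)}$. By Lemma \ref{l:jac} and \eqref{e:geom}, there are $j\ge0$ and an irreducible representation $\tau_2$ of some $\GL_u$, with $\supp\tau_2\subset\supp\tau$, such that $\Theta_i^{a+j}(\tau_2\rtimes\sigma)$ has a non-zero basic part.

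Representations induced from proper parabolic subgroups have no basic part. So Lemma \ref{l:ind} and \eqref{e:first} leave two possibilities. Either $u=i=0$ and $a+j=a_0$, or $u>0$ and $\supp\tau_2=[a_0,a+j-1]$. The lemma holds in both cases.
\end{proof}

\begin{lemma}\label{l:chain}
Let $\Delta_1,\dots,\Delta_l$ be segments in $a_0+\Z$, listed so that the right ends are non-increasing and, for equal right ends, the left ends are non-decreasing. Put $\zeta=Z(\Delta_1)\times\dots\times Z(\Delta_l)$. If $h\ge1$ and $\Theta^a_h(\zeta\rtimes\sigma)\ne0$, the list contains segments $[c_1,d_1],\dots,[c_h,d_h]$ with
$$a>c_1>\dots>c_h,\qquad d_1>\dots>d_h\ge a_0.$$
\end{lemma}

\begin{proof}
We use induction on $l$, for all $a$ at once. By Lemma \ref{l:base}, $a_0$ lies in one of the segments. So $l\geq1$, and $\Delta_1=[c,d]$ has $d\ge a_0$. Write $\zeta=Z[c,d]\times\zeta'$. We have $r_jZ[c,d]=Z[c,c+j-1]\bx Z[c+j,d]$. By Lemma \ref{l:ind}, one of the following holds:
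\begin{enumerate}
\item[(i)] $\Theta^a_h(\zeta'\rtimes\sigma)\ne0$;
\item[(ii)] $c<a$ and $\Theta^c_h(\zeta'\rtimes\sigma)\ne0$;
\item[(iii)] $c<a$ and $\Theta^c_{h-1}(\zeta'\rtimes\sigma)\ne0$.
\end{enumerate}
In the first two cases the inductive hypothesis gives the required segments. In the third it gives $h-1$ segments whose left ends are less than $c$. By the ordering of the list, their right ends are then less than $d$. Put $\Delta_1$ in front of them.
\end{proof}

\begin{proposition}\label{p:vanish}
If $\pi$ is irreducible with cuspidal support $\fc=(\rho_1,\dots,\rho_l;\sigma)$ and $\Theta^a_h(\pi)\ne0$, then $\fc$ contains $R_h$.
\end{proposition}

\begin{proof}
Since the $R_h$ increase, we may assume that $h$ is as large as possible among all irreducible representations with support $\fc$. Then $\Theta^a_{h+1}$ vanishes on all finite length representations with support $\fc$, so $\Theta^a_h$ is left exact on them.

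Embed $\pi$ in $\tau\rtimes\sigma$ with $\tau$ irreducible. Embed $\tau$ in $\rho\times\zeta$, where $\supp\rho$ avoids $a_0+\Z$ and $\zeta$ is as in Lemma \ref{l:chain}. By left exactness and \eqref{e:pull}, $\Theta^a_h(\zeta\rtimes\sigma)\ne0$. If $h\le h_0$, apply Lemma \ref{l:base}. If $h>h_0$, the segments of Lemma \ref{l:chain} satisfy $c_i\le a-i$ and $d_i\ge a_0+h-i$. So they contain the segments in \eqref{e:R}.
\end{proof}

\section{Non-vanishing}

The next lemma replaces $a$ by a larger value, for which only one kind of term in Kudla's filtration survives.

\begin{lemma}\label{l:reduce}
Let $\tau$ be a rectangle in $a_0+\Z$ with $h$ rows, $v$ columns and first content $c$. Put $b=c+v$ and $t=hv+a_0-b$. Assume $c<a\le b$, $a_0<b$ and $t\ge0$. In type I assume also $-(c+v-h)<a$.
\begin{enumerate}
\item[(1)] If $\Theta^b_i(\tau\rtimes\sigma)\ne0$ then $\Theta^a_i(\tau\rtimes\sigma)\ne0$.
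\item[(2)] $r_t\Theta^b_*(\tau\rtimes\sigma)$ is assembled from the representations
$$\big((\tau_1\times\tau_3^*)\bx\sigma'^\vee\big)\langle\ell(\tau_2)\rangle,$$
where $\tau_1\bx\tau_2\bx\tau_3$ runs over the factors \eqref{e:KL} with $\supp\tau_2=[a_0,b-1]$. In type II, $\tau_3$ is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\pi=\tau\rtimes\sigma$. By \eqref{e:geom}, the only characters of $\GL_1$ in $r_1\pi$ are $\nu^c$ and, in type I, $\nu^{-(c+v-h)}$. So $\nu^x$ does not occur for $x\in[a,b-1]$. Lemma \ref{l:jac} then shows that the $\nu^x$-component of $r_1\Theta^x_i(\pi)$ is $\nu^x\bx\Theta_i^{x+1}(\pi)$. This gives (1).

By Lemma \ref{l:jac} and \eqref{e:geom}, $r_t\Theta^b_*(\pi)$ is assembled from terms
$$\big(Z[b,b+j-1]\times\tau_1\times\tau_3^*\big)\bx\Theta_*^{b+j}(\tau_2\rtimes\sigma),$$
where $\tau_2$ has size $b+j-a_0$. By Lemma \ref{l:ind} and \eqref{e:first}, the last factor is $\sigma'^\vee\langle\ell(\tau_2)\rangle$ if $\supp\tau_2=[a_0,b+j-1]$, and is zero otherwise. The largest content of $\tau$ is $b-1$, so only $j=0$ contributes.
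\end{proof}

\begin{proposition}\label{p:nonvanish}
For every $h\ge0$ there is an irreducible $\pi$ with cuspidal support $(R_h;\sigma)$ and $\Theta^a_h(\pi)\ne0$.
\end{proposition}

\begin{proof}
It is enough to find such a $\pi$ of finite length. Suppose first $h\le h_0$. If $a\le a_0$, take $\pi=\sigma$. If $a>a_0$, take $\tau$ irreducible with support $[a_0,a-1]$ and $\ell(\tau)=\max(h,1)$. By Lemma \ref{l:ind}, $\Theta^a_*(\tau\rtimes\sigma)=\sigma'^\vee\langle\ell(\tau)\rangle$, which is non-zero in degree $h$.

Now suppose $h>h_0$, and put $v=h+1+a_0-a\ge2$. The groups involved are $G_r$ and $G'_{r'}$, with
$$r=hv,\qquad r'=(h+1)(v-1).$$
Let $\tau$ be the rectangle with $h$ rows, $v$ columns and first content $a-1$. Its support is $R_h$, and its last box has content $a_0$.

\medskip\noindent\emph{Type II, or type I with $a+a_0>0$.}
Lemma \ref{l:reduce} applies, with $b=a_0+h$ and $t=h(v-1)$. Let $\xi$ be the partition $((v-1)^h)$. Apply the exact functor $\Hom_K(\xi,-)$ in the $\GL_t$ variable to Lemma \ref{l:reduce}(2). By \eqref{e:ch}, the term attached to $\lambda\subset\mu$ is counted with multiplicity
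$$\langle s_\lambda\, s_{(v^h)/\mu},\,s_\xi\rangle=\langle s_{(v^h)/\mu},\,s_{\xi/\lambda}\rangle.$$
The first function on the right is the Schur function of $(v-\mu_h,\dots,v-\mu_1)$. The second is that of $(v-1-\lambda_h,\dots,v-1-\lambda_1)$ if $\lambda\subset\xi$, and zero otherwise. So the multiplicity is $1$ if $\mu_i=\lambda_i+1$ for all $i$, and $0$ otherwise.

Thus $\mu/\lambda$ has one box in each row. The box in row $i$ has content at most $a_0+h-i$, with equality only in the last column. Since $\supp\tau_2=[a_0,a_0+h-1]$, the diagram $\mu/\lambda$ is the last column. Exactly one term survives, and it has $\ell(\tau_2)=h$. Hence $\Theta^b_h(\tau\rtimes\sigma)\ne0$, and so $\Theta^a_h(\tau\rtimes\sigma)\ne0$.

\medskip\noindent\emph{Type I with $a+a_0\le0$.}
Exchange the two groups, and write $\Theta'_*=\Tor^{G'}_*(\omega,-)$. The new parameters $1-a$ and $1-a_0$ have positive sum. Put $h'=v-1$. The corresponding rectangle $\tau'$ has $h'$ rows and $h+1$ columns, so $\pi'=\tau'\rtimes\sigma'$ is a representation of $G'_{r'}$. By the case just proved, $X=\Theta'_{h'}(\pi')$ is non-zero. By Proposition \ref{p:vanish}, $\Theta'_q(\pi')=0$ for $q>h'$.

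For $\chi$ an unramified character of $\GL_1^r$, let $\pi=\chi\rtimes\sigma$. By \eqref{e:frob}, $\Tor^G_p(Y,\pi)$ is the homology of $\Z^r$ with coefficients in a twist of the $\sigma^\vee$-isotypic part of the Jacquet module of $Y$. It vanishes for $p>r$, and for $p=r$ it is the space of invariants. The module $X$ has finite length and is supported on unramified characters and $\sigma^\vee$. So we can choose $\chi$ with $\Tor_r^G(X,\pi)\ne0$. Similarly $\Tor_p^{G'}(Y,\pi')=0$ for $p>r'$ and all $Y$.

Both $\Tor_p^G(\Theta'_q(\pi'),\pi)$ and $\Tor_p^{G'}(\Theta^a_q(\pi),\pi')$ are $E^2$ terms of spectral sequences converging to $\Tor_{p+q}^{G\times G'}(\omega,\pi\bx\pi')$. The first shows that the limit is non-zero in degree $r+h'$. The second then shows that $\Theta^a_q(\pi)\ne0$ for some $q\ge r+h'-r'=h$. By Proposition \ref{p:vanish} the support of $\pi$ contains $R_q$. It has only $r=|R_h|$ entries besides $\sigma$, so $q=h$ and the support is $(R_h;\sigma)$.
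\end{proof}

Suppose now that $\fc$ is any support containing $R_h$. Let $\rho$ be the product of its remaining entries, and take $\pi$ as in Proposition \ref{p:nonvanish}. By Lemma \ref{l:semi}, $\Theta^a_h(\rho\rtimes\pi)\ne0$. Together with Proposition \ref{p:vanish}, this proves:

\begin{theorem}\label{t:main}
Let $\fc=(\rho_1,\dots,\rho_l;\sigma)$ be a cuspidal support and $h\ge0$. There is an irreducible $\pi$ with support $\fc$ and $\Theta^a_h(\pi)\ne0$ if and only if $\fc$ contains $R_h$.
\end{theorem}

\begin{corollary}\label{c:block}
Suppose exactly $r$ of the $\rho_i$ are unramified characters of $\GL_1$, and put $d=a_0-a$. The Bernstein component of $\omega$ which pairs with $\fc$ is zero if $r+d<0$. Otherwise its projective dimension is
$$\max\{h\ge0\mid h(h+1+d)\le r\}.$$
\end{corollary}

\begin{proof}
Decompose the component into isotypic parts for an open compact subgroup of $G'$. Each part is a finitely generated $G$-module, by Lemma \ref{l:fg}. By Lemma \ref{l:pd}, the projective dimension is the largest $h$ for which $\Theta^a_h$ is non-zero on an irreducible representation in the inertial class of $\fc$. Some support in this class contains $R_h$ if and only if $|R_h|\le r$.
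\end{proof}

\section{Type II dual pairs}

From now on $\omega$ has the unitary normalization, so $a=\frac{1+m-n}2$ and $a_0=1-a$. Then \eqref{e:R} is the multiset $R_h$ of the Introduction, and it is stable under $x\mapsto-x$. By \eqref{e:dual}, Theorem \ref{t:main} gives Theorem \ref{t:II}(1). Corollary \ref{c:block}, with $d=n-m$ and the largest value $r=m$, gives Theorem \ref{t:II}(2).

We turn to Theorem \ref{t:unitary}, so $D=F$. The factors of a unitary representation may be written in any order. Those whose support meets $a+\Z$ are rectangles with first content $c=\frac{u-v}2$ and last content $-c$, where $u$ and $v$ are the numbers of rows and columns. The $L$-function of such a factor is $\prod_{y\in[c,c+v-1]}L(s,\nu^y)$. So it is critical if and only if
\begin{equation}\label{e:critical}
c<a\le c+v,
\end{equation}
and its height is then $u$. No other factor is critical. The non-critical factors are $a$-regular, and the critical ones are self-dual. By \eqref{e:dual} and \eqref{e:pull}, it suffices to compute with $\Theta_*^a(\pi)$, where $\pi=\tau_1\times\dots\times\tau_l$ is a product of critical factors. We order them so that their first contents satisfy $c_1\le\dots\le c_l$. The empty product has $\Theta^a_*$ equal to $1_{n-m}$ in degree $0$ if $n\ge m$, and to zero if $n<m$.

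\subsection{The top degree}

Apply Lemma \ref{l:ind} to $\tau_1$. A term with $j\ge1$ comes from a subdiagram of $\tau_1$ with support $[a-j,a-1]$. This subdiagram contains the first box, so $a-j\le c_1$, and it has at most $u_1$ rows. The remaining factors are then all $(a-j)$-regular. Hence $\Theta_*^{a-j}(\tau_2\times\dots\times\tau_l)$ lies in degree $0$, and the term lies in degrees at most $u_1$. By induction on $l$, $\Theta_i^a(\pi)=0$ for $i>\max u_p$.

Conversely, let $\tau$ be one critical factor, and put $b=c+v$. By \eqref{e:critical}, $1-b\le a_0\le-c$, so the bottom row has a box of content $a_0$. There is exactly one diagram $(v^u)/\lambda$ with support $[a_0,b-1]$. It consists of the last column and the bottom row from that box on, and it has $u$ rows. Lemma \ref{l:reduce} gives $\Theta^a_u(\tau)\ne0$. By Lemma \ref{l:semi}, $\Theta^a_u(\rho\times\tau)\ne0$ for $\rho$ the product of the other factors. This proves Theorem \ref{t:unitary}(1).

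\subsection{The big theta lift}

Assume $n\ge m$, so $a\le a_0$, and put $Z=1_{n-m}=Z[a,a_0-1]$. The representation $\pi\times Z$ is irreducible by unitarity. By \cite{Min} it is the unique irreducible quotient of $\Theta_0^a(\pi)$.

Suppose $\pi=\rho\times\tau$ with $\tau$ critical of height $1$. By part (1) and \eqref{e:EP}, $\Theta^a_0(\tau)=\tau\times Z+\Theta^a_1(\tau)$ in the Grothendieck group, with $\Theta^a_1(\tau)\ne0$. By Lemma \ref{l:semi}, $\Theta^a_0(\pi)$ has more $K'$-fixed vectors than $\pi\times Z$ when $K'$ is small. So it is reducible.

For the converse we use three known facts.
\begin{enumerate}
\item[(a)] A product of rectangles is irreducible unless two of them have all four corner contents strictly ordered in the same direction \cite{Tad3,LM2}.
\item[(b)] The columns $\delta_y$ of a rectangle, indexed by their top contents $y$, are essentially square integrable. The rectangle is the quotient of $\delta_{c+v-1}\times\dots\times\delta_c$ by the sum of the submodules obtained by replacing one adjacent product $\delta_{y+1}\times\delta_y$ by its maximal proper submodule \cite[Theorem 1]{LM1}.
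\item[(c)] If $\delta$ is essentially square integrable and $E$ is irreducible, then $\delta\times E$ has a unique maximal proper submodule \cite{LM2}.
\end{enumerate}
The automorphism $g\mapsto{}^tg^{-1}$, applied to both groups, preserves $\omega$ by the Fourier transform. It reverses products and takes irreducible representations to their contragredients. So \eqref{e:pull} has a mirror image:
\begin{equation}\label{e:mirror}
\Theta^a_i(\pi\times Y)\simeq\Theta^a_i(\pi)\times Y
\end{equation}
whenever $Y$ is a rectangle whose last content is less than $a_0$.

Now suppose all heights are at least $2$. We prove $\Theta_0^a(\pi)\simeq\pi\times Z$ by induction on $l$. Write $\pi=\tau\times\pi'$, where $\tau=\tau_l$ has the largest first content $c$. Put $\Pi=\pi'\times Z\simeq\Theta^a_0(\pi')$. Let $\delta=\delta_{a_0}$, and let $X,X',Y,Y'$ be the rectangles formed by the columns $\delta_y$ of $\tau$ with
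$$y>a_0,\qquad y\ge a_0,\qquad y<a_0,\qquad y\le a_0,$$
respectively. They are non-empty, since $c<a_0\le c+v-u$ and $u\ge2$. By (b), $\tau$ is the pushout of
\begin{equation}\label{e:push}
X'\times Y\longleftarrow X\times\delta\times Y\longrightarrow X\times Y'.
\end{equation}

The last contents of $Y$ and $Y'$ are $a_0-u$ and $a_0+1-u$, both less than $a_0$ because $u\ge2$. Each factor of $\pi'$ has first content at most $c$ and last content at least $a_0$. Compared with $Z$, the rectangles $Y$ and $Y'$ have smaller first content and no smaller largest content. By (a), the products of $Y$ or $Y'$ with $\pi'$ or $\Pi$ are therefore irreducible, so their factors commute. Now \eqref{e:mirror} gives
$$\Theta^a_0(Y\times\pi')\simeq Y\times\Pi,\qquad\Theta^a_0(Y'\times\pi')\simeq Y'\times\Pi.$$

Apply the right exact functor $\Theta^a_0(-\times\pi')$ to \eqref{e:push}. The representations $X$, $X'$, $\delta$ and $X\times\delta$ are $a$-regular. By \eqref{e:pull}, $\Theta^a_0(\pi)$ is the pushout of
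$$X'\times Y\times\Pi\longleftarrow X\times\delta\times Y\times\Pi\longrightarrow X\times Y'\times\Pi.$$
By naturality the left arrow is induced from \eqref{e:push}. The right arrow is induced from some surjection $\delta\times Y\times\Pi\to Y'\times\Pi$. By (c), this surjection has the same kernel as the one induced from $\delta\times Y\to Y'$. So the pushout is $\tau\times\Pi=\pi\times Z$. This completes the proof of Theorem \ref{t:unitary}.

\section{Example: $(\GL(m),\GL(m))$}\label{s:example}

Here $a=a_0=\frac12$, and
$$R_1=\{-\tfrac12,\tfrac12\},\qquad R_2=\{-\tfrac32,-\tfrac12,-\tfrac12,\tfrac12,\tfrac12,\tfrac32\}.$$
The projective dimension of $\omega$ is $\lfloor(\sqrt{4m+1}-1)/2\rfloor$. It is $1$ for $2\le m\le5$, and $2$ for $6\le m\le11$.

By Theorem \ref{t:unitary}, a unitary $\pi$ has no higher $\Ext$ groups exactly when $L(s,\pi)$ is regular at $\frac12$. It was shown in \cite{CLLTZ} that for $m\le3$ and any irreducible $\pi$, poles of both $L(s,\pi)$ and $L(s,\pi^\vee)$ at $\frac12$ force a non-zero higher $\Ext$ group. This fails for $m=5$.

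Let $Y$ be the $2\times2$ rectangle with first content $-\frac12$, and let $\pi=\nu^{1/2}\times Y$. The two factors have the same largest content, so $\pi$ is irreducible by (a). Both $L(s,Y)$ and $L(s,\nu^{-1/2})$ have a pole at $\frac12$, and hence so do $L(s,\pi)$ and $L(s,\pi^\vee)$. On the other hand $\nu^{1/2}$ is $a$-regular, and the last content of $Y$ is $-\frac12$. By \eqref{e:pull} and \eqref{e:mirror}, $\Theta^a_*(\pi)$ is $\pi$ in degree $0$. So $\Ext^i_{\GL(5)}(\omega,\pi^\vee)=0$ for all $i>0$.

\section{Type I Dual Pairs}\label{s:typeI}

Let $(G,G')=(G(W),G(V))$ be any type I pair. Passing to contragredients in Theorem \ref{t:main} and Corollary \ref{c:block}, and restoring the character $\chi_V$, we obtain the following.

\begin{theorem}\label{t:I}
Let $\fc=(\rho_1,\dots,\rho_l;\sigma)$ be a cuspidal support for $G$, with $\sigma$ a representation of $G(W_0)$. Let $V_0$ be the first occurrence of $\sigma$ in the Witt tower of $V$. Define $R_h$ by \eqref{e:R}, with $a=a(W,V)$ and $a_0=a(W_0,V_0)$.
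\begin{enumerate}
\item[(1)] There is an irreducible $\pi$ with support $\fc$ and $\Ext^h_G(\omega,\pi)\ne0$ if and only if, after replacing some $\rho_i$ by their conjugate duals, the $\rho_i$ include the multiset of characters $\chi_V\nu^x$, $x\in R_h$.
\item[(2)] Let $r$ be the number of $\rho_i$ of the form $\chi_V\nu^x$, and let $d=a_0-a$. The Bernstein component of $\omega$ attached to $\fc$ is zero if $r+d<0$. Otherwise its projective dimension is $\max\{h\ge0\mid h(h+1+d)\le r\}$.
\end{enumerate}
\end{theorem}

To compare different components we use the conservation relation \cite{SZ}. The tower of $V$ has a companion tower, and the Witt indices of the first occurrences of any irreducible representation of $G(W)$ in the two towers add up to $\dim W$. If $V$ is orthogonal, the companion has the same discriminant and the other Hasse invariant. If $V$ is symplectic, it is the same tower with $\omega$ twisted by $\det$.

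\begin{lemma}\label{l:aniso}
If $W_0$ is anisotropic, each integer from $0$ to $\dim W_0$ is the Witt index of the first occurrence of some irreducible representation of $G(W_0)$.
\end{lemma}

\begin{proof}
Let $A_n$ be the set of irreducible representations occurring at Witt index $n$. Adding a hyperbolic plane to $V$ tensors $\omega$ with $\Sch(W_0)$. So $A_n\subset A_{n+1}$, and once two consecutive sets agree the sequence is constant. A representation occurring at index $0$ in the companion tower first occurs at index $\dim W_0$. So the sequence increases strictly up to that point.
\end{proof}

\begin{corollary}\label{c:proj}
The oscillator representation is a projective $G(W)$-module if and only if $W$ is anisotropic or the Witt index $n$ of $V$ is at least $\dim W-1$.
\end{corollary}

\begin{proof}
The anisotropic case is clear. In Theorem \ref{t:I} let $n_0$ be the Witt index of $V_0$, and let $2t=\dim W-\dim W_0$. Then $r\le t$, $n_0\le\dim W_0$ and $d=n-n_0-t$. If $n\ge\dim W-1$, then $d\ge t-1\ge r-1$, and no $h\ge1$ satisfies $h(h+1+d)\le r$.

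Suppose $W$ is isotropic and $n\le\dim W-2$. Take $W_0$ anisotropic, $r=t\ge1$, and $\sigma$ with $n_0=\min(n,\dim W_0)$, as Lemma \ref{l:aniso} allows. Then $0\le r+d\le 2r-2$, so the component is non-zero and $h=1$ satisfies the inequality.
\end{proof}

Finally consider $(\Sp(2m),\Or(N))$ with $N$ even. Let $d_0\in\{0,2,4\}$ be the dimension of the anisotropic kernel of $V$. For $j\in\Z$ put
$$
e(j)=\begin{cases}
d_0&j\equiv1\pmod4\\
4-d_0&j\equiv3\pmod4\\
1&j\text{ even},\ d_0=2\\
3&j\text{ even},\ d_0\ne2.
\end{cases}
$$

\begin{theorem}\label{t:Sp}
The projective dimension of $\omega$ as an $\Sp(2m)$-module is the largest $h\ge0$ for which there is an integer $j\ge m+1-\frac N2-h$ with
\begin{equation}\label{e:Sp}
h(h+N-2m)+(h+j)^2+e(j)\le2m+1.
\end{equation}
\end{theorem}

\begin{proof}
Consider the pairs $(W_0,V_0)$ which carry two cuspidal representations corresponding to each other. For such a pair put
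$$j=a(W_0,V_0),\qquad e=\dim W_0+1-j^2=\dim V_0-(j-1)^2.$$
We claim that $e(j)$ is the least value of $e$ for given $j$, with $V_0$ in the tower of $V$.

The conservation relation gives two involutions on these data. Lifting the representation of $\Sp(W_0)$ to the companion tower fixes $W_0$, changes the tower, and sends $j$ to $-j$. Twisting the representation of $\Or(V_0)$ by $\det$ and lifting it fixes $V_0$, and sends $j$ to $2-j$. Both preserve $e$. Their composite shifts $j$ by $2$ and changes the tower, which replaces $d_0$ by $4-d_0$. So it suffices to check the claim for $j=1$ and $j=0$.

If $j=1$ then $e=\dim V_0\ge d_0$. Equality is attained, by Lemma \ref{l:aniso} applied to the anisotropic orthogonal space. If $j=0$ then $e=\dim V_0-1$ and $\dim V_0=\dim W_0+2$. For $d_0=2$ we can take $W_0=0$, giving $e=1$. For $d_0\ne2$ we have $e\ge3$, since $\Or(1,1)$ has no basic representations. A cuspidal representation of $\Sp(2)$ does not occur in the split tower in dimension $0$ or $2$. By the conservation relation it first occurs in dimension $4$ in both towers, giving $e=3$. This proves the claim.

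In Theorem \ref{t:I}(2), the maximum is attained at some $h\ge a-j$, where $a=m+1-\frac N2$. The largest available value of $r$ is $\frac12(2m+1-j^2-e(j))$. With this value, $h(h+1+j-a)\le r$ is the inequality \eqref{e:Sp}. Conversely, \eqref{e:Sp} and $h\ge\max(0,a-j)$ force $r\ge0$ and $r+j-a\ge0$. So the component exists, and has projective dimension at least $h$.
\end{proof}

For $N>2m$ we may always take $j=-h$. Every degree $h$ with $h(h+N-2m)\le2m-3$ therefore occurs, and no degree with $h(h+N-2m)>2m+1$ occurs. For $N=2m+2$ the projective dimension is about $\sqrt{2m}$.

\end{document}
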